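\documentclass[12pt, a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Spherical shells maximise the principal Robin eigenvalue with a large parameter in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the sets of given volume which maximise the principal eigenvalue of the Laplacian with a large attractive Robin parameter. In every dimension the maximiser among all bounded Lipschitz sets exists, is unique up to translation, and is a spherical shell. This proves a conjecture of Freitas and Krej\v{c}i\v{r}\'{\i}k for all large values of the parameter. We also find the asymptotics of the optimal shell and of the maximal eigenvalue.
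\end{abstract}

\section{Introduction}

Let $\Omega\subset\Rbb^m$, $m\ge2$, be a non-empty bounded open set with Lipschitz boundary $\Gamma$. Nothing is assumed about its topology. For $\gamma>0$, consider the problem
\begin{equation}\label{eq:bvp}
-\Delta u=\lambda u\quad\text{in }\Omega,\qquad
\frac{\partial u}{\partial n}=\gamma u\quad\text{on }\Gamma,
\end{equation}
where $n$ is the exterior unit normal. Its lowest eigenvalue is
\begin{equation}\label{eq:Lam}
\Lambda(\Omega;\gamma)=\min_{v\in H^1(\Omega)\setminus\{0\}}
\frac{\int_\Omega|\nabla v|^2\,dx-\gamma\int_\Gamma v^2\,ds}{\int_\Omega v^2\,dx}\,.
\end{equation}
The number $-\Lambda$ is the least rate of absorption in $\Omega$ that balances a boundary source of strength $\gamma$, see \cite{LOS}.

For a fixed piecewise smooth $\Omega$, the behaviour of $\Lambda(\Omega;\gamma)$ as $\gamma\to+\infty$ was described by Levitin and Parnovski \cite{LP}. We let $\Omega$ vary, and ask which set of a given volume has the largest $\Lambda(\Omega;\gamma)$ when $\gamma$ is large.

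\begin{rem}
We write $d=m-1$ throughout. The letters $c,C$ denote positive constants depending only on $m$. The notation $f\sim g$ means that $f/g\to1$, and $f\asymp g$ means that $c\le f/g\le C$.
\end{rem}

\section{Basic examples and earlier results}

\begin{exmp}\label{ex:exp}
For $v=e^{\gamma x_1}$ we have $\int_\Gamma v^2>\int_\Gamma v^2n_1=2\gamma\int_\Omega v^2$. Hence $\Lambda(\Omega;\gamma)<-\gamma^2$ for every $\Omega$, cf.\ \cite{GS}.
\end{exmp}

\begin{exmp}\label{ex:smooth}
For piecewise smooth domains without cusps, $\Lambda\sim-C_\Omega\gamma^2$, where $C_\Omega\ge1$ is determined by the tangent cones \cite{LP}. Corners can therefore only lower the leading term. For smooth domains,
\[
\Lambda(\Omega;\gamma)=-\gamma^2-H_{\max}\gamma+o(\gamma),
\]
where $H_{\max}$ is the maximum of the sum of the principal curvatures \cite{PP}. A \emph{shell} $\{R_1<|x|<R_2\}$ has a smaller $H_{\max}$ than the ball of the same volume.
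\end{exmp}

Bareket \cite{Ba} conjectured that the ball maximises $\Lambda$ among sets of given volume. Freitas and Krej\v{c}i\v{r}\'{\i}k \cite{FK} disproved this by comparing balls with shells. They proposed the following replacement, which is supported by the computations in \cite{AFK}.

\begin{conj}\label{conj}
Among sets of given volume, $\Lambda(\Omega;\gamma)$ is maximised by a ball when $\gamma$ is below a critical value, and by a shell when $\gamma$ is above it.
\end{conj}

The ball is a local maximiser \cite{FNT}. For small $\gamma$ it is a global maximiser in the plane \cite{FK}, and among convex sets in any dimension \cite{GKP}. It is also the maximiser if the area of $\Gamma$ is prescribed instead of the volume \cite{AFK,BFNT,Zh}. The exact range of its optimality in the plane was found by Dai, Sun and Zhang, with computer assistance.

\begin{thm}[\cite{DSZ}]
The disk maximises $\Lambda(\Omega;\gamma)$ among planar Lipschitz domains of area $\pi$ if and only if $\gamma\le\gamma_c\approx4.1115$.
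\end{thm}

Maximisers exist for all $\gamma$ in a relaxed class of measurable sets \cite{BC}, but none of these works identifies them once the ball has lost. The asymptotics of Example~\ref{ex:smooth} cannot do so either: they are not uniform in $\Omega$, and $H_{\max}$ can be made arbitrarily small at fixed volume. We shall prove Conjecture~\ref{conj} for all large $\gamma$, in every dimension.

\section{Reduction to a volume estimate}

Our main result is as follows.

\begin{thm}\label{th:main}
For every $m\ge2$ there is a number $\gamma_m$ with the following property. If $\gamma V^{1/m}\ge\gamma_m$, then there is a shell $A$ of volume $V$ such that
\[
\Lambda(\Omega;\gamma)\le\Lambda(A;\gamma)
\]
for every bounded Lipschitz open set $\Omega\subset\Rbb^m$ of volume $V$. Equality holds only for translates of $A$.

As $\gamma\to+\infty$ with $V$ fixed, the radii $R_1<R_2$ of $A$ satisfy
\[
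R_2\sim\Big(\frac{d\,V\gamma}{m|S^d|\log\gamma}\Big)^{1/d},\qquad
R_2-R_1\sim\frac md\,\frac{\log\gamma}{\gamma},
\]
and
\[
\Lambda(A;\gamma)=-\gamma^2-(d+o(1))\Big(\frac{m|S^d|}{d\,V}\Big)^{\frac1{m-1}}
\gamma^{\frac{m-2}{m-1}}(\log\gamma)^{\frac1{m-1}}.
\]
\end{thm}

\begin{rem}
We do not estimate $\gamma_m$, and our argument does not reach the values of $\gamma$ at which the ball gives way to a shell.
\end{rem}

It is convenient to rescale so that the eigenvalue becomes $-1$. The parameter is then slightly less than $1$, and we put $\eps=1-\gamma^2$. From now on, asymptotic notation refers to $\eps\to+0$ and is uniform in $\Omega$.

\begin{defn}
We call $\Omega$ \emph{admissible} if $\Lambda(\Omega;\gamma)\ge-1$, that is,
\begin{equation}\label{eq:adm}
\gamma\int_\Gamma v^2\le\int_\Omega\big(|\nabla v|^2+v^2\big)\qquad\text{for all }v\in H^1(\Omega).
\end{equation}
\end{defn}

We first describe the model shell. Given a large $R$, put $J_*(t)=(1+t/R)^d$, and let $U$ solve
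\[
(J_*U')'=J_*U\quad(t>-R),\qquad U(0)=1,\quad U'(0)=0 .
\]
Thus $u(x)=U(|x|-R)$ satisfies $\Delta u=u$. Elementary comparison gives $U^2\ge ce^t$ for $t\ge0$ and $U\ge\cosh t$ for $t\le0$. For $|t|=O(\log R)$, Gronwall's lemma gives
\begin{equation}\label{eq:U}
U=\big(1+O(\tfrac{\log R}R)\big)\cosh t,\qquad U'=\big(1+O(\tfrac{\log R}R)\big)\sinh t .
\end{equation}
Set
\[
p=U^2-1,\qquad E=U'^2+p,\qquad p_\pm=p\,\one_{\{\pm t>0\}},\qquad E_\pm=E\,\one_{\{\pm t>0\}}.
\]

\begin{lem}\label{lem:model}
For small $\eps$ there are $R,a,b,\kappa>0$ such that $U'(a)=\gamma U(a)$, $U'(-b)=-\gamma U(-b)$ and
\begin{equation}\label{eq:stat}
U(a)^2\Big(\eps-\frac{\gamma d}{R+a}\Big)=U(-b)^2\Big(\eps+\frac{\gamma d}{R-b}\Big)=1+\kappa .
\end{equation}
With $w=a+b$, $M=\int_0^apJ_*$ and $W=(1+\kappa)\int_{-b}^aJ_*$, we have
\begin{equation}\label{eq:asy}
\begin{gathered}
\eps R\to d,\quad a\sim b\sim\tfrac12\log R,\quad U(-b)^2\sim\frac R{2d},\quad\kappa\sim\frac{db}R,\\
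M=Rw+O(R),\quad\Big(\eps-\frac{\gamma d}R\Big)M\to\frac12,\quad W=w+o(1).
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Let $l=\log(1/\eps)$ and $R=\gamma d\eps^{-1}(1+u/l)$, where $\frac1{4d}\le u\le\frac1d$. Put $P=U'/U$ and
\[
T=U^2P'=U^2\Big(1-P^2-\frac{d\,P}{R+t}\Big).
\]
Then $(J_*T)'=d\,J_*UU'/(R+t)^2$ and $T(0)=1$. Hence $P$ is increasing, and as long as $p\le Rl^2$,
\begin{equation}\label{eq:T}
T=1-\frac{d\,t}R+\frac{d\,p}{2R^2}+O(l^3R^{-2}).
\end{equation}
It follows that $P$ takes the values $\gamma$ and $-\gamma$ at points $a$ and $-b$ with $U(a)^2\sim Rl/(du)$ and $U(-b)^2\sim R/(2d)$. So
\[
T(a)-T(-b)=\frac lR\Big(\frac1{2u}-d+o(1)\Big),
\]
and this vanishes for some $u$, which gives \eqref{eq:stat}. For this $u$, \eqref{eq:T} yields $p(a)=2Rw+O(R)$. The remaining assertions follow from \eqref{eq:U}, \eqref{eq:stat} and \eqref{eq:T}.
\end{proof}

Fix these numbers. The shell $A_*=\{R-b<|x|<R+a\}$ has the positive eigenfunction $U(|x|-R)$, so $\Lambda(A_*;\gamma)=-1$. Note that
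\begin{equation}\label{eq:vol}
(1+\kappa)|A_*|=W|S^d|R^d .
\end{equation}

\begin{thm}\label{th:vol}
Let $\eps$ be sufficiently small, depending only on $m$. If $\Omega$ is admissible and $|\Omega|\le|A_*|$, then $\Omega$ is a translate of $A_*$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Denote the original large parameter by $\gamma_0$. Among shells of volume $V$, the ball included, $\Lambda(\cdot;\gamma_0)$ attains a maximum $-k^2$. Indeed, by \eqref{eq:Lam} it is upper semicontinuous in $R_1\ge0$ and tends to $-\infty$ as $R_1\to\infty$. By Example~\ref{ex:exp}, and Example~\ref{ex:smooth} for the ball, $\gamma=\gamma_0/k$ tends to $1$ from below as $\gamma_0V^{1/m}\to\infty$. After dilation by $k$, the largest value of $\Lambda(\cdot;\gamma)$ among shells of volume $k^mV$ is $-1$.

We claim that $k^mV\le|A_*|$. The field $X=\nabla\log U(|x|-R)$ satisfies $\operatorname{div}X=1-|X|^2$ and $|X|\le\gamma$ in $A_*$, and $X\cdot n=\gamma$ on $\partial A_*$. For $t>1$, the field $Y=X(\cdot/t)$ on $tA_*$ therefore has $\max(\operatorname{div}Y+|Y|^2)<1$. Integrating $\operatorname{div}(v^2Y)$, we get $\Lambda(tA_*;\gamma)>-1$, and the claim follows.

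By Theorem~\ref{th:vol}, every set of volume $V$ with $\Lambda(\cdot;\gamma_0)\ge-k^2$ is a translate of $A=k^{-1}A_*$. This applies in particular to the best shell. The asymptotic formulae follow from $k^mV=|A_*|\sim|S^d|R^d\log R$ and $k^2-\gamma_0^2=\eps k^2\sim d\gamma_0^2/R$.
\end{proof}

\begin{rem}
To prove Theorem~\ref{th:vol}, we cut $U$ at its minimum and transplant the two halves to $\Omega$ separately. In the plane this is classically done with the distances to the boundary components, see \cite{PW,He}, and \cite{FK,ABG,DSZ} for Robin conditions. We replace these distances by the potentials of two transport problems. The first potential is convex, and is constructed as in \cite{Br,CK}. It controls curvature through the Gauss map, an idea which we take from Almgren \cite{Al}. The second is a Monge potential, to which we apply the needle decomposition of \cite{CFM,Kl}. Neither construction requires $\Omega$ to have a hole.
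\end{rem}

\section{Proof of Theorem~\ref{th:vol}}

Let $\Omega$ be admissible, with $|\Omega|\le|A_*|\le CR^dw$. The proof consists of several lemmas. Two of them are one-dimensional, and their proofs are postponed to Section~\ref{sec:1d}.

\begin{lem}\label{lem:moser}
If $\psi$ is $1$-Lipschitz, then $\sup_\Omega e^\psi\le C\int_\Omega e^\psi$.
\end{lem}

\begin{proof}
Let $f=e^{q\psi}$, $q\ge1$. The Sobolev inequality for $f\one_\Omega$ and \eqref{eq:adm} with $v=\sqrt f$ give
\[
\|f\|_{L^{m/d}(\Omega)}\le C\Big(\int_\Omega|\nabla f|+\int_\Gamma f\Big)\le Cq^2\int_\Omega f .
\]
Iterate this with $q=(m/d)^j$, $j=0,1,\dots$
\end{proof}

\subsection*{The outer potential}

For $k=(k_1,\dots,k_d)$, write $\bar k=\frac1d\sum k_i$ and $J_k(t)=\prod(1+k_it/R)$. We denote the vector $(1,\dots,1)$ by $\one$.

\begin{lem}\label{lem:Psi}
There are a constant $c_*>0$ and a convex body $Z$ with the following properties. Let $r=c_*R$, and let $\Psi+r$ be the signed distance to $\partial Z$, negative inside $Z$. Let $k_i/R\in[0,1/r]$ be the principal curvatures of the $C^{1,1}$ surface $\Sigma=\{\Psi=0\}$. For $y\in\Sigma$ put
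\[
I_y=\{t>-r/2:\ y+t\nabla\Psi(y)\in\Omega\},\qquad\mu(y)=\frac1M\int_{I_y}p_+J_k\,dt .
\]
Then $\Psi\le Cw$ on $\Omega$,
\begin{equation}\label{eq:mass}
\int_\Sigma\mu\ge|S^d|R^d,
\end{equation}
and almost everywhere on $\Sigma$
\begin{equation}\label{eq:alt}
\mu\le k_1\cdots k_d\qquad\text{or}\qquad\bar k\ge3 .
\end{equation}
\end{lem}

\begin{proof}
For $h\in C(S^d)$, let $\psi_h(x)=\max_\omega(x\cdot\omega-h(\omega))$. We minimise
\[
\int_\Omega\int_0^{\psi_h(x)}p_+(t)\,dt\,dx+MR^d\int_{S^d}h .
\]
Replacing $h$ by $\max_{x\in\overline\Omega}(x\cdot\omega-\psi_h(x))$ does not increase $h$ and does not change $\psi_h$ on $\Omega$. So we may restrict ourselves to an equi-Lipschitz family. On this family the functional is coercive, and a minimiser exists. Write $\psi=\psi_h$. At almost every $x$ the maximising $\omega$ is unique and equals $\nabla\psi(x)$. Varying $h$, we find that
\begin{equation}\label{eq:push}
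\nabla\psi\ \text{ maps the measure }\ p_+(\psi)\one_\Omega\,dx\ \text{ to }\ MR^d\,d\omega .
\end{equation}

Put $M_0=MR^d|S^d|$ and $\rho_1=-\min\psi$. For $\rho\le\rho_1$, let $Z_\rho=\{\psi\le-\rho\}$, and let $\psi^\rho+\rho$ be the signed distance to $\partial Z_\rho$. The function $\psi^\rho$ is convex and depends continuously on $\rho$. Also $\psi^\rho\ge\psi$, with equality on $Z_\rho$. Thus $\mathcal M(\rho)=\int_\Omega p_+(\psi^\rho)$ is continuous, is at least $M_0$, and equals $M_0$ for very negative $\rho$.

Call $x\notin Z_\rho$ \emph{sharp} if the normal cone of $Z_\rho$ at the point nearest to $x$ has dimension at least two. At almost every sharp point, $1/\dist(x,Z_\rho)$ is an eigenvalue of the pointwise Hessian of $\psi^\rho$. If $\rho<\rho_1$ and $x\notin Z_\rho$ is not sharp, then the normal at the nearest point is the maximising $\omega$ there, and so $\psi^\rho(x)=\psi(x)$.

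Suppose that $\rho\le r$ and $\mathcal M(\rho)\le2M_0$. Lemma~\ref{lem:moser} gives $\psi^\rho\le Cw$ on $\Omega$. For $v=e^{\gamma\psi^\rho}$, convexity and the divergence theorem give $\int_\Gamma v^2\ge\int_\Omega v^2(2\gamma+\Delta\psi^\rho)$, with the pointwise Laplacian. By \eqref{eq:adm},
\[
\gamma\int_\Omega v^2\Delta\psi^\rho\le\eps\int_\Omega v^2 .
\]
By \eqref{eq:U}, $c\,p_+(\psi^\rho)\le v^2\le C(1+p_+(\psi^\rho))$ on $\Omega$. Hence the sharp points contribute at most $Cr\eps M_0$ to $\mathcal M(\rho)$. Fix $c_*\le1/(3d)$ so small that this is at most $M_0/2$. For $\rho<\rho_1$ we obtain $\mathcal M(\rho)\le\frac32M_0$. By continuity, this bound holds for all $\rho\le\min(r,\rho_1)$.

Suppose that $\rho_1\le r$. The set $Z_{\rho_1}$ lies in a hyperplane, with unit normal $\omega_0$, say. If $x\notin Z_{\rho_1}$ is not sharp, the normal cone at its nearest point is $\Rbb\omega_0$. Both $\pm\omega_0$ are maximising there, because this point minimises $\psi$. So at almost every such $x$ we have $\psi^{\rho_1}=\psi$ and $\nabla\psi=\pm\omega_0$. By \eqref{eq:push} these points contribute nothing, and $\mathcal M(\rho_1)\le M_0/2$, which is impossible.

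We may therefore take $Z=Z_r$ and $\Psi=\psi^r$. Then \eqref{eq:mass} is the inequality $\mathcal M(r)\ge M_0$. At almost every sharp point of $\Sigma$, $\max k_i=1/c_*\ge3d$. For a Borel set $B\subset\Sigma$ without sharp points, \eqref{eq:push} and the area formula give $\int_B\mu\le R^d|\nabla\Psi(B)|\le\int_Bk_1\cdots k_d$. This proves \eqref{eq:alt}.
\end{proof}

\subsection*{The inner potential}

Put
\[
\tau=\frac{w^{3/2}}R,\qquad\vartheta(u)=\tau\min\{6,\max(3-u,0)\}.
\]
For $\iota\in\{0,1\}$ and a number $\theta>0$, define the non-increasing functions
\[
G^\iota=\theta\Big(\frac{E_-}{\sqrt{1+E_-}}+\iota\vartheta\Big),\qquad G=G^1 .
\]

\begin{lem}\label{lem:in}
There are positive numbers $L\sim R/(2db)$, $\alpha\sim b/L$, $\theta\asymp be^{-b}$ and $\lambda=o(1)$ such that the following holds for any fixed $C_1$ and small $\eps$. Let $N\subset(-L,\infty)$ be an open interval, and let $J>0$ on $N$, with $J^{1/d}$ concave. Let $[s,s')\subset N$, $s\ge-C_1w$, and let $\iota:(s,s')\to\{0,1\}$ be measurable. If
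\begin{equation}\label{eq:bal}
\int_s^{s'}G^\iota J\le\alpha\int_{N\cap(-L,s)}J,
\end{equation}
then
\begin{equation}\label{eq:in}
\int_s^{s'}\big(E_-+\iota\vartheta+(1+\lambda)G^\iota\big)J\le\gamma\big(p_-(s)+\beta\big)J(s).
\end{equation}
Here $\beta=\frac12$ if $s<-b/2$, and $\beta=\frac16$ otherwise. In the latter case one may take $\beta=0$, provided that $\iota\equiv0$ and $s-4\in\overline N$.
\end{lem}

From now on in this section, $\iota$ is the indicator function of $\{\Psi<4\}$. Let
\[
K=\{x:\ \Psi(x)<0,\ 0<\dist(x,\Omega)<R\}.
\]
Continue $G^\iota$ to $u<-L$ as a constant, and minimise the convex functional
\[
\alpha\int_K\max(\Theta+L,0)\,dx+\int_\Omega\int_{\Theta(x)}^\infty G^{\iota(x)}(u)\,du\,dx
\]
over $1$-Lipschitz functions $\Theta$ on $\Rbb^m$. Truncation to $[-L,3]$ does not increase it, so there is a minimiser with $\Theta\ge-L$. Write $\max(\Theta+L,0)=\max_{0\le\sigma\le1}\sigma(\Theta+L)$. The minimax theorem gives a function $0\le\sigma\le\one_K$, equal to $1$ on
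\[
S=K\cap\{\Theta>-L\},
\]
such that $\Theta$ remains a minimiser when the first integrand is replaced by $\sigma(\Theta+L)$. Taking the first variation, we see that $\Theta$ maximises $\int\Theta'(f_1-f_0)$ over $1$-Lipschitz functions $\Theta'$, where
\[
f_0=\alpha\sigma,\qquad f_1=G^\iota(\Theta)\one_\Omega .
\]
In particular, $\int f_0=\int f_1$.

Apply Lemma~\ref{lem:moser} to $-|x-x_j|$, where the points $x_j\in\Omega$ are $1$-separated, and sum over $j$. This shows that there are at most $C|\Omega|$ such points. Hence $|K|\le CR^m|\Omega|$, and $\int_\Omega e^{-\Theta}\le C\int_\Omega(1+f_1/\theta)\le R^C$. Using Lemma~\ref{lem:moser} again, we can fix $C_1$, depending only on $m$, such that
\[
\Psi\le C_1w\quad\text{and}\quad\Theta\ge-C_1w\qquad\text{on }\overline\Omega .
\]

We use the needle decomposition theorem \cite[Theorems 1.2, 1.4, 1.5]{Kl} in the following form. Let $f_1-f_0$ be bounded and compactly supported, with integral zero, and let $\Theta$ be a maximiser as above. Then there is a family of disjoint open segments, called \emph{needles}, with these properties.
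\begin{itemize}
\item[(i)] The function $\Theta$ is differentiable at each point of a needle, and increases along it with unit speed. Outside the needles, $f_1=f_0$ almost everywhere.
\item[(ii)] Lebesgue measure on the union of the needles is a mixture of measures $J(u)\,du$ on the individual needles, where $u=\Theta$, $J>0$ and $J^{1/d}$ is concave.
\end{itemize}
In our case $f_0f_1=0$, so both functions vanish almost everywhere outside the needles. By Kantorovich duality, an optimal plan moves $f_0$ to $f_1$ along the needles, in the direction of increasing $\Theta$. Applying this to arbitrary measurable families of needles, we obtain one more property.
\begin{itemize}
\item[(iii)] On almost every needle, $\int_{u<u_0}(f_1-f_0)J\,du\le0$ for all $u_0$.
\end{itemize}

Thus almost every point with $f_1>0$ is preceded on its needle by a point of $K$. Since $\Psi$ is convex and negative on $K$, we have almost everywhere in $\Omega$
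\begin{equation}\label{eq:angle}
\begin{aligned}
\nabla\Psi\cdot\nabla\Theta\ge0\quad&\text{where }\Psi>0>\Theta,\\
|\nabla\Theta|=1\quad&\text{where }\Psi<4,\ \Theta<3 .
\end{aligned}
\end{equation}

We also need a simple fact about boundary integrals. For any Borel function $f\ge0$,
\begin{equation}\label{eq:slice}
\int_\Gamma f\,ds\ge\int\Big(\sum_{N\cap\Gamma}fJ\Big)\,dN,
\end{equation}
where $dN$ is the mixing measure on the set of needles. Indeed, for continuous $f$ the left-hand side is the limit of $(2h)^{-1}\int_{\dist(x,\Gamma)<h}f\,dx$ as $h\to+0$, and Fatou's lemma applies. The resulting inequality between measures extends to Borel functions. The same proof works for the normal rays of $\Sigma$, with $J=J_k$.

Define the weights
\[
(\beta_-,\beta_+)(t,u)=
\begin{cases}
(\frac12,\frac12),&u<-b/2,\\
(\frac16,\frac23),&u\ge-b/2,\ t<4,\\
(0,1),&u\ge-b/2,\ t\ge4 .
\end{cases}
\]
Functions of $(t,u)$ are regarded as functions on $\Rbb^m$ through $t=\Psi$, $u=\Theta$. In particular, $p_+$ and $E_+$ are evaluated at $\Psi$, while $p_-$, $E_-$, $\vartheta$ and $G^\iota$ are evaluated at $\Theta$.

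\begin{lem}\label{lem:inner}
We have
\[
\gamma\int_\Gamma(p_-+\beta_-)\ge\int_\Omega\big(E_-+\iota\vartheta+\lambda G^\iota\big)+\alpha|S| .
\]
\end{lem}

\begin{proof}
Take a needle and a component $(s,s')$ of its intersection with $\Omega$ on which $f_1\not\equiv0$. By (iii), this component is preceded by a point of $K$, and \eqref{eq:bal} holds. In particular, $s$ corresponds to a point of $\Gamma$ inside the needle. If $\Psi\ge4$ at this point, then the needle extends at least $4$ units backwards, and $\iota\equiv0$ on $(s,s')$ by convexity. So \eqref{eq:in} holds with $\beta=\beta_-$.

The integrand in \eqref{eq:in} vanishes wherever $f_1$ does. Sum over the components, integrate over the needles, and use \eqref{eq:slice} together with $\int f_1=\int f_0\ge\alpha|S|$.
\end{proof}

\subsection*{The test function}

Put $z(t,u)=\min(|t|,1)\min(|u|,1)$ if $tu<0$, and $z=0$ otherwise. Fix $\chi\in C_0^\infty(-1,1)$ with $\chi=1$ near $0$. Our test function is $v=v_0+\eta$, where $v_0>0$,
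\[
v_0^2=1+p_+(t)+p_-(u)-\tfrac18z^2\one_{\{t<0<u\}},\qquad
\eta=R^{-1}\chi(t)\chi(u)(t-u).
\]
If $t=u$, then $v=U(t)$. The small term $\eta$ will penalise a displacement of the two halves of $U$ relative to each other. Clearly,
\begin{equation}\label{eq:vb}
v^2\ge(p_++\beta_+)+(p_-+\beta_-).
\end{equation}

Where $\Psi>0>\Theta$, \eqref{eq:angle} gives
\[
|\nabla v_0|^2\le\frac{(1+p_+)U'(\Psi)^2+(1+p_-)U'(\Theta)^2}{1+p_++p_-}
\le U'(\Psi)^2+U'(\Theta)^2-cz^2 .
\]
Where $\Psi<0<\Theta$, we have $|\nabla z|\le2$, and so $|\nabla v_0|^2\le z^2/14$. For a function $f(t,u)$ and $|q|\le1$, write $\mathcal Q[f]=f_t^2+f_u^2+2qf_tf_u+f^2$, and let
\[
D(t,u,q)=\mathcal Q[v_0+\eta]-\mathcal Q[v_0].
\]
Since $v_0$ is $C^{1,1}$ in the square $|t|,|u|<1$, the function $D$ is Lipschitz with constant $C/R$. It vanishes outside this square. Using \eqref{eq:angle} once more, we get, for some constant $c_0>0$,
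\begin{equation}\label{eq:vi}
|\nabla v|^2+v^2\le1+E_++E_--c_0z^2+D(\Psi,\Theta,\nabla\Psi\cdot\nabla\Theta)
\end{equation}
almost everywhere in $\Omega$.

Substitute \eqref{eq:vb} and \eqref{eq:vi} into \eqref{eq:adm}, apply Lemma~\ref{lem:inner}, and add $\kappa|\Omega|$ to both sides. The result is
\begin{equation}\label{eq:key}
(1+\kappa)|\Omega|\ge\gamma\int_\Gamma(p_++\beta_+)+\int_\Omega Y+\alpha|S|,
\end{equation}
where
\[
Y=\kappa+c_0z^2+\iota\vartheta+\lambda G^\iota-E_+-D .
\]
We estimate the right-hand side separately on each normal ray of $\Sigma$.

\begin{lem}\label{lem:out}
Let $k\in[0,1/c_*]^d$ and $J=J_k$. Let $I\subset(-r/2,C_1w)$ be a finite union of open intervals with disjoint closures, and let $\partial I$ be the set of their endpoints other than $-r/2$. Let $u(t)$ be a $1$-Lipschitz function on $(-r/2,\infty)$ with $u\ge-C_1w$ on $I$. Suppose that $\mu=M^{-1}\int_Ip_+J$ satisfies \eqref{eq:alt}. Put
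\[
\Gc=\gamma\sum_{\partial I}(p_++\beta_+)J+\int_IYJ\,dt+\alpha\int_{S'}J\,dt,
\]
where $u=u(t)$, $q=u'(t)$ and $\iota=\one_{\{t<4\}}$. Here $S'=\{t\in(-r/2,0)\setminus I:u(t)>-L\}$ if $\mu>0$, and $S'=\emptyset$ if $\mu=0$. Then, for small $\eps$,
\[
\Gc\ge W\mu .
\]
Equality is possible only if $I=\emptyset$, or if $I=(-b,a)$ and $k=\one$.
\end{lem}

We can now finish the proof of Theorem~\ref{th:vol}. By \eqref{eq:slice}, almost every normal ray meets $\Gamma$ in finitely many points with $t>-r/2$. After merging adjacent intervals, we may apply Lemma~\ref{lem:out} with $I=I_y$ and $u=\Theta$. The set $S'$ lies in $S$, apart from finitely many points, and $Y>0$ where $\Psi\le-r/2$. So \eqref{eq:key}, \eqref{eq:mass} and \eqref{eq:vol} give
\[
(1+\kappa)|\Omega|\ge\int_\Sigma\Gc\ge W\int_\Sigma\mu\ge(1+\kappa)|A_*| .
\]

Since $|\Omega|\le|A_*|$, equality holds throughout. Thus almost every $I_y$ is empty or equal to $(-b,a)$. As $\beta_+\ge\frac12$, equality also shows that $\Gamma$ has no area in the connected open set $A'=\{-b<\Psi<a\}$. A Lipschitz boundary with this property does not meet $A'$, and hence $A'\subset\Omega$. Consequently $k=\one$ almost everywhere, $\Sigma$ is a sphere of radius $R$, and $A'$ is a translate of $A_*$. Comparing volumes, we get $\Omega=A'$. \qed

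\section{One-dimensional estimates}\label{sec:1d}

It remains to prove Lemmas~\ref{lem:in} and~\ref{lem:out}. In both, large terms cancel. To display the cancellation, put
\[
g=2\gamma U|U'|-E=\gamma^2-(|U'|-\gamma U)^2-\eps p .
\]
For any smooth $J$,
\begin{equation}\label{eq:cal}
\pm\gamma(pJ)'-EJ=gJ\pm\gamma pJ'\qquad\text{for }\pm t>0 .
\end{equation}
By \eqref{eq:U}, for $|t|\le C_1w$,
\begin{equation}\label{eq:g}
g=1-e^{-2|t|}-\eps p+O\big(w/R+w^2U^2/R^2\big).
\end{equation}
The equation for $U$ also shows that $(g+\eps p)'=o(1)$ within a bounded distance of $a$ or $-b$. Recall that $e^{2b}\asymp R$.

\subsection*{Choice of the parameters}

Let $J_{s,H}(u)=\max\{1+H(u-s)/d,0\}^d$, and define
\begin{align*}
F(s,H)&=\gamma(p_-(s)+\beta)-\int_s^\infty\big(E_-+\vartheta+(1+\lambda)G\big)J_{s,H},\\
Q(s,H)&=\int_s^\infty GJ_{s,H}-\alpha\int_{-L}^sJ_{s,H}.
\end{align*}
Then $F$ is decreasing and $Q$ is increasing in $H$. In this subsection $\beta=\frac12$. We shall choose $L,\alpha,\theta,\lambda$ so that
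\begin{equation}\label{eq:tan}
F=Q=0,\quad\nabla(F+Q)=0\qquad\text{at }(s,H)=\Big(-b,\frac d{R-b}\Big).
\end{equation}

The functions $F$ and $Q'=(1+\lambda)Q$ depend only on $L$, $\theta'=(1+\lambda)\theta$ and $\alpha'=(1+\lambda)\alpha$. By \eqref{eq:cal}, for $s<0$,
\begin{equation}\label{eq:F}
F=\gamma\beta+\int_s^0\big(gJ_{s,H}-\gamma pJ_{s,H}'\big)-\int_s^3\big(\vartheta+(1+\lambda)G\big)J_{s,H}.
\end{equation}
Let $L=R/(2db\varkappa)$ with $\frac12\le\varkappa\le2$, and determine $\theta'$ and $\alpha'$ from the conditions $F=Q'=0$ in \eqref{eq:tan}. The first integral in \eqref{eq:F} is $b+O(1)$ at that point. So $\theta'\sim\sqrt2\,be^{-b}$ and $\alpha'\sim b/L$.

Use the variables
\[
\xi=-b-s,\qquad\zeta=HL .
\]
The point in \eqref{eq:tan} becomes $(0,o(1))$. From \eqref{eq:U}, \eqref{eq:asy}, \eqref{eq:g} and \eqref{eq:F} we obtain
\begin{equation}\label{eq:lim}
\frac Fb=1-e^\xi-\frac\varkappa2\zeta e^{2\xi}+o(1),\qquad
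\frac{Q'}b=e^\xi-j(\zeta)+o(1),
\end{equation}
where $j(\zeta)=\int_0^1\max\{1-\zeta x/d,0\}^d\,dx$. Differentiating the integrals shows that the errors tend to zero in $C^1$ on compact sets, and in $C^2$ near the origin.

At the origin, the main terms have gradients $(-1,-\varkappa/2)$ and $(1,1/2)$. By the intermediate value theorem, there is $\varkappa=1+o(1)$ for which $\nabla F$ and $\nabla Q'$ are parallel at the point in \eqref{eq:tan}. Writing $\nabla Q'=-(1+\lambda)\nabla F$ there defines $\lambda=o(1)$, and \eqref{eq:tan} holds.

We still have to check that $\lambda>0$. Put $h=\lambda G+\vartheta$. With $J=J_k$ and $\delta=t-s$, define
\begin{align*}
\Nc(t,s,k)={}&\frac\gamma2J(t)+\kappa\int_t^0J\\
&+\alpha\int_{-L}^sJ(u+\delta)\,du+\int_s^3h(u)J(u+\delta)\,du .
\end{align*}
If all the $k_i$ are equal and $H=J'(t)/J(t)$, then
\begin{equation}\label{eq:N}
\Nc+J(t)(F+Q)(s,H)=\gamma U(s)^2J(t)+\kappa\int_t^0J-\int_s^0E(u)J(u+\delta)\,du .
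\end{equation}
Since $E'J_*=2(U'^2J_*)'$, the $s$-derivative of the right-hand side at $(-b,-b,\one)$ is $2U'(\gamma U+U')J_*|_{-b}=0$. By \eqref{eq:tan}, the function
\begin{equation}\label{eq:Ns}
\partial_s\Nc=\alpha J(\delta-L)+\int_s^3h'(u)J(u+\delta)\,du
\end{equation}
vanishes at this point too. As $\alpha\asymp w^2/R$ is much larger than $\tau$, we conclude that
\begin{equation}\label{eq:lam}
\lambda G(-b)\sim\alpha .
\end{equation}
In particular, $\lambda>0$.

\subsection*{Proof of Lemma~\ref{lem:in}}

We may assume that $s<3$ and $J(s)=1$. By concavity, $J\le J_{s,H}$ on $N$ for some $H$. Denote the left-hand side of \eqref{eq:in} by $\mathcal I$ and the right-hand side by $B$.

For $0\le\nu\le1/\theta$, the function $E_-+\iota\vartheta+(1+\lambda-\nu)G^\iota$ is non-negative and increasing in $\iota$. Adding $\nu$ times \eqref{eq:bal}, we therefore get
\begin{equation}\label{eq:lag}
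B-\mathcal I\ge F(s,H)+\nu Q(s,H),\qquad0\le\nu\le1/\theta .
\end{equation}
With $s_-=\max(-s,0)$, \eqref{eq:bal} also gives the cruder bound
\begin{equation}\label{eq:dir}
\mathcal I\le\frac{Ce^{s_-}}\theta\int_s^{s'}G^\iota J\le\frac{Ce^{s_-+b}}L\int_{-L}^sJ_{s,H}.
\end{equation}

Suppose first that $\beta=0$. Then $H\le d/4$, because $J>0$ on $(s-4,s)$. If $s\ge-c_1$, with $c_1$ a small constant, then $\mathcal I\le Cs_-^3\le\gamma p_-(s)$, as required. In all remaining cases $B\ge ce^{2s_-}$. For $H>0$, the last integral in \eqref{eq:dir} is at most $1/H$. So we may assume that
\begin{equation}\label{eq:zeta}
\zeta\le Ce^{b-s_-}.
\end{equation}
Let $X$ be a large constant. We distinguish three cases.

\emph{Case $\xi\le-X$.} By monotonicity, it suffices to show that $F\ge0$ when equality holds in \eqref{eq:zeta}. Then $H\le CwR^{-1/2}e^{-s_-}$, and \eqref{eq:F} and \eqref{eq:g} give
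\[
F\ge\gamma\beta+\int_0^{s_-}(1-e^{-2t})\,dt-Cbe^{s_--b}-o(1).
\]
(For $s\ge0$ this follows directly from the definition of $F$.) If $s_-\le1$, the right-hand side is positive, since $\beta\ge\frac16$ or $s_-\ge c_1$. If $1\le s_-\le b-X$, the integral is at least $s_-/2$, while $be^{s_--b}\le2e^{-X}s_-$. So $F>0$ if $X$ is large.

\emph{Case $\xi\ge X$.} If $\zeta\ge-1$, then \eqref{eq:dir} gives $\mathcal I\le Ce^{-\xi}B\le B$. If $\zeta\le-1$, then $F$ is at least its value at $\zeta=-1$. Since $\eps L\to0$, \eqref{eq:F} shows that this value is at least $b(ce^{2\xi}-Ce^\xi)>0$. We now fix $X$.

\emph{Case $|\xi|\le X$.} Let $\zeta(\xi)$ be the zero of $Q$. By \eqref{eq:lim}, $F+Q/\theta$ increases with $\zeta$ between $\zeta(\xi)$ and the bound \eqref{eq:zeta}. Use \eqref{eq:lag} with $\nu=1/\theta$ for $\zeta\ge\zeta(\xi)$, and with $\nu=0$ otherwise. It then suffices to prove that $f_\eps(\xi)=F(\xi,\zeta(\xi))/b$ is non-negative.

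By \eqref{eq:lim}, $f_\eps$ converges uniformly, and in $C^2$ near $0$, to
\[
f=1-j-\tfrac12\zeta j^2,\qquad\text{where }j=j(\zeta)=e^\xi .
\]
We have $j\le(1-e^{-\zeta})/\zeta$, and so $1/j\ge\frac\zeta2+\frac\zeta2\coth\frac\zeta2\ge1+\frac\zeta2$. Hence $\frac12\zeta j\le1-j$ and
\[
f(\xi)\ge(1-e^\xi)^2 .
\]
On the other hand, $f_\eps(0)=f_\eps'(0)=0$ by \eqref{eq:tan}. Thus $f_\eps\ge0$ on $[-X,X]$ for small $\eps$. \qed

\subsection*{Proof of Lemma~\ref{lem:out}}

If $\mu=0$, then $Y\ge\kappa-C/R>0$ on $I$, and the assertion is clear. We assume that $\mu>0$ and $\Gc\le W\mu$, and show that then equality holds, $I=(-b,a)$ and $k=\one$.

\emph{Step 1: the model ray.} Put
\[
\Oc(t,k)=\gamma U(t)^2J(t)-\int_0^t(E-\kappa)J .
\]
We claim that the function
\begin{equation}\label{eq:crit}
\Oc(t_1,k)+\Nc(t_0,s,k)-Wk_1\cdots k_d
\end{equation}
vanishes, together with its gradient, at $t_1=a$, $t_0=s=-b$, $k=\one$.

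The $s$-derivative was treated above. By symmetry, we may therefore take $s=t_0$ and $k_i=R/\varrho$ for all $i$. By \eqref{eq:tan} and \eqref{eq:N}, the product $\varrho^d(\Oc+\Nc)$ then agrees to first order with
\[
\gamma\sum_{i=0,1}U(t_i)^2(\varrho+t_i)^d-\int_{t_0}^{t_1}\big(U'^2+U^2-1-\kappa\big)(\varrho+t)^d\,dt .
\]
At the model point this equals $WR^d$. Its derivatives in $t_0$ and $t_1$ vanish by \eqref{eq:stat}. Changing $\varrho$ with the radii $\varrho+t_i$ fixed only perturbs the eigenfunction of $A_*$ in its own quadratic form, so this derivative vanishes as well. The claim follows.

Evaluating \eqref{eq:crit} at the model point by means of \eqref{eq:cal}, \eqref{eq:g}, \eqref{eq:asy} and \eqref{eq:lam}, we also get
\begin{equation}\label{eq:W}
W=a+\frac12+\alpha\int_{-L}^0J_*+o(1).
\end{equation}

\emph{Step 2: a rough estimate.} Let
\[
\Phi=1-\mu+d\mu(\bar k-1).
\]
If $\bar k\ge3$, then $\Phi\ge1+\mu$. If $\mu\le k_1\cdots k_d$, write
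\[
\Phi=\big(1-(d+1)\mu+d\mu^{1+1/d}\big)+d\mu\big(\bar k-\mu^{1/d}\big).
\]
Both terms are non-negative by the inequality of the means, and $\Phi=0$ only if $\mu=1$ and $k=\one$. Near this point, the first term is at least $c(\mu-1)^2$. The second is at least $c(\bar k-\mu^{1/d})$, which in turn is at least $c|k-\bar k\one|^2$. By compactness,
\begin{equation}\label{eq:Phi}
\Phi\ge c\big((\mu-1)^2+|k-\one|^2\big)\qquad\text{if }\mu\le k_1\cdots k_d .
\end{equation}

Let $t_1=\sup I$, $I^+=I\cap(0,\infty)$ and $\ell=|I\cap(-r/2,0)|$. Let $\Pi$ be the sum of $p_+$ over the left endpoints of $I$. By \eqref{eq:cal}, \eqref{eq:g} and \eqref{eq:asy},
\begin{align*}
\gamma\sum_{\partial I}p_+J-\int_IE_+J\ge{}&(2-o(1))\Pi+\int_{I^+}(1-e^{-2t})\,dt\\
&+dW\mu(\bar k-1)-\frac\mu2-C\mu|k-\one|-o(1+\mu).
\end{align*}
A gap of $I^+$ ending at $t$ removes at most $t^2\le(1+o(1))p(t)$ from the integral. So the first two terms on the right are together at least $t_1-\frac12+\frac12\Pi$.

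Next, $I$ meets $(0,C_1w)$, and $u\ge-C_1w$ on $I$. Hence, going down from $0$, the first $L-3C_1w$ units of length of the complement of $I$ belong to $S'$. Since $J$ is increasing and $\alpha L^2=O(R)$,
\[
\alpha\int_{S'}J\ge\alpha\int_{-L}^0J_*-C|k-\one|-\frac{Cw\ell}R-o(1).
\]
(If $\ell+L\ge r/2$, this inequality is trivial for large $C$.) Finally, $J\ge2^{-d}$, and
\begin{equation}\label{eq:deep}
\vartheta(u)+\tfrac12c_0z(t,u)^2\ge2\tau\qquad\text{for }t\le-1\text{ and all }u .
\end{equation}
As $w/R=o(\tau)$, this absorbs the term $Cw\ell/R$.

Adding these estimates and using \eqref{eq:W}, we obtain
\begin{align*}
\Gc-W\mu\ge{}&W\Phi+(t_1-a)-C|\mu-1|-C(1+\mu)|k-\one|-o(1+\mu)\\
&+\gamma\Big(\sum_{\partial I}\beta_+J-\frac32\Big)+c\Big(\Pi+\tau\ell+\int_Iz^2\Big).
\end{align*}
If $\mu\le1/(10m)$, then $\Phi\ge\frac9{10}$ and $a-t_1\le a\le\frac23W\Phi$. Otherwise, the bound $\mu\le(1+o(1))e^{2(t_1-a)}$ gives $a-t_1\le C|\mu-1|+o(1)$. Also $|\mu-1|+(1+\mu)|k-\one|\le C(\Phi+\sqrt\Phi)$. Since $W\to\infty$ and $\Gc\le W\mu$, we conclude that
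\begin{equation}\label{eq:rough}
\frac14W\Phi+c\Big(\Pi+\tau\ell+\int_Iz^2\Big)+\gamma\sum_{\partial I}\beta_+J\le\frac32+o(1).
\end{equation}

We use \eqref{eq:rough} twice. First, all its terms are bounded. Hence $\mu=1+o(1)$, $k=\one+o(1)$, and \eqref{eq:Phi} applies. The highest component $(t_0,t_1)$ of $I$ has $-C/\tau\le t_0\le C$, so $J(t_0)=1+o(1)$ and $t_1=a+o(1)$. Moreover $u(t_1)\ge-b/2$, since otherwise $z=1$ on an interval of length $b/4$.

The points $t_0$ and $t_1$ thus already contribute at least $\frac32-o(1)$ to the left-hand side of \eqref{eq:rough}. It follows that
\[
I=(t_0,t_1),\qquad s:=u(t_0)<-b/2,\qquad\int_Iz^2=o(1).
\]
As $u$ is $1$-Lipschitz, the last two properties force $t_0<-1$, and then $u(0)=o(1)$. Put
\[
\delta=t_0-s,\qquad\xi=-b-s,\qquad\phi(t)=t-\delta-u(t).
\]
The function $\phi$ is non-decreasing and vanishes at $t_0$. In particular,
\begin{equation}\label{eq:delta}
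0\le\phi(0)=-\delta+o(1).
\end{equation}
Note also that $|\delta|\le C/\tau$, $|\xi|\le Cw$ and $t_0+b=\delta-\xi$.

\emph{Step 3: the exact estimate.} We have $u\ge t-\delta$ for $t<t_0$ and $u\le t-\delta$ for $t>t_0$. Since $G$ and $\vartheta$ are non-increasing, it follows that
\begin{equation}\label{eq:split}
\Gc\ge\Oc(t_1,k)+\Nc(t_0,s,k)+\mathcal Z-\int_{-1}^1DJ,
\end{equation}
where
\[
\mathcal Z=\int_{t_0}^4\big(\vartheta(u(t))-\vartheta(t-\delta)+c_0z^2\big)J\,dt
\]
has a non-negative integrand.

Now $\mu$ is a smooth function of $(t_1,k)$, and $|t_1-a|\le C(|\mu-1|+|k-\one|)$. By Step~1, the function
\[
\Oc(t_1,k)+\Nc(-b,-b,k)-W\big(1+d\mu(\bar k-1)\big)
\]
vanishes with its gradient at $(a,\one)$. Its second derivatives near this point are bounded independently of $\eps$. Indeed, by \eqref{eq:cal}, the only term of $\Oc+\Nc$ with unbounded derivatives is $\int_0^{t_1}p\,(\gamma J'-\eps J)$. This term equals $(\gamma d\bar k/R-\eps)M\mu+o(1)$ in $C^2$, which is $dW\mu(\bar k-1)+O(1)$ by \eqref{eq:asy}. So \eqref{eq:Phi} gives
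\begin{equation}\label{eq:one}
\Oc(t_1,k)+\Nc(-b,-b,k)-W\mu\ge(W-C)\Phi .
\end{equation}

The derivatives $\partial_t\Nc$ and $\partial_s\Nc$ vanish at the model point. Differentiating the definition of $\Nc$ and \eqref{eq:Ns}, and using $\alpha L\sim b$ and $\kappa=O(w/R)$, we find for $t$ between $-b$ and $t_0$
\begin{align*}
|\partial_t\Nc(t,-b,k)|&\le\frac{Cw}R\Big(|k-\one|+\frac{|t+b|}R\Big),\\
|\partial_s\Nc(t,-b,k)|&\le C\alpha\Big(|k-\one|+\frac{|t+b|}R\Big).
\end{align*}
By \eqref{eq:Ns} and \eqref{eq:lam}, for $-C_1w\le s\le-b/2$,
\[
\partial_s^2\Nc(t_0,s,k)\ge|h'(s)|J(t_0)-C\alpha/R\ge c\alpha e^{-b-s}.
\]
We integrate first in $t$ and then in $s$, and absorb the cross terms by Young's inequality. Together with \eqref{eq:split} and \eqref{eq:one}, this gives
\begin{equation}\label{eq:two}
\Gc-W\mu\ge\tfrac12W\Phi+c\alpha\min(\xi^2,|\xi|)+\mathcal R,
\end{equation}
where
\[
\mathcal R=\mathcal Z-\int_{-1}^1DJ-\frac{Cw}{R^2}\,\delta^2 .
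\]

It remains to estimate $\mathcal R$. If $\delta\le-5$, then \eqref{eq:deep} on $(\delta+3,-1)$ gives $\mathcal Z\ge c\tau|\delta|$. Since $|D|\le C/R$ and $|\delta|\le R$, we get $\mathcal R>0$, contrary to $\Gc\le W\mu$. So $|\delta|\le5$.

On $(1,2)$ we have $|u|\le2+o(1)$ and $\phi\ge\phi(1)$. As $\vartheta'=-\tau$ on $(-3,3)$,
\[
\mathcal Z\ge c\tau\min(\phi(1),1).
\]
Because $\tau R\to\infty$ and $\mathcal R\le0$, we must have $\phi(1)=o(1)$. Then $\delta=o(1)$ by \eqref{eq:delta}.

Replacing $u(t)$ by $t-\delta$ changes $\int DJ$ by at most
\[
\frac CR\int_{-1}^1(\phi+\phi')\le\frac CR\,\phi(1)\le\mathcal Z .
\]
After this replacement, write $f(t)=v_0(t,t-\delta)$ and $\eta(t)=R^{-1}\delta\chi(t)\chi(t-\delta)$. The function $f$ is $C^{1,1}$, and integration by parts gives
\[
\int DJ=2\int\eta\,\big(fJ-(Jf')'\big)\,dt+O(\delta^2/R^2).
\]
Outside the interval between $0$ and $\delta$, $f$ is $U(t)$ or $U(t-\delta)$, so the bracket is $O(|k-\one|/R+|\delta|/R^2)$. Inside this interval, $f=1+o(1)$ and $f'=o(1)$. There $f''=2+o(1)$ if $\delta>0$, and $f''=o(1)$ if $\delta<0$. In both cases the bracket equals $-\operatorname{sign}\delta+o(1)$. Hence
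\[
\int DJ\le-\frac{(2-o(1))\,\delta^2}R+\frac{|k-\one|^2}R .
\]
Substituting this into \eqref{eq:two} and using \eqref{eq:Phi}, we arrive at
\[
0\ge\Gc-W\mu\ge\tfrac14W\Phi+c\alpha\min(\xi^2,|\xi|)+\frac{\delta^2}R .
\]
Thus $\Gc=W\mu$ and $\Phi=\xi=\delta=0$. This means that $k=\one$, $t_1=a$ and $t_0=-b$. \qed

\end{document}
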